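\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\btau}{{\boldsymbol\tau}}
\newcommand{\bsigma}{{\boldsymbol\sigma}}
\newcommand{\eps}{\varepsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Doublings and critical measures]{The neck distribution of a minimal surface doubling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study arbitrary sequences of embedded minimal surfaces converging with multiplicity two to a nondegenerate minimal surface $\Sigma$ in a closed $3$-manifold. With no hypothesis on genus, curvature or the shape of the necks, we show that their flux through $\Sigma$ is asymptotically a critical measure for the Coulomb energy of the Jacobi operator. Such a measure has a diffuse part of explicit density and a part carried by curves that solve a free boundary problem, and it gives a sharp lower bound for the genus.

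Conversely, for a generic metric, every smooth closed curve solving this free boundary problem carries the necks of a sequence of embedded doublings. When $|A|^2+\Ric(\nu,\nu)>0$ there are infinitely many such curves, whatever the Morse index of $\Sigma$.
\end{abstract}

\maketitle

\section{Introduction}

Sequences of embedded minimal surfaces of bounded area are well understood as long as the genus or the Morse index stays bounded: a subsequence converges smoothly away from finitely many points \cite{CS85,Sha17}. Without such a bound, the general theory supplies only a varifold limit \cite{All72}. Even when the limit is a smooth surface of multiplicity two, the way in which it is approached is a delicate matter; see \cite{BMW25} for a regularity theory under an additional topological hypothesis.

Examples of this kind of convergence come from the doubling constructions of Kapouleas, in which two copies of a minimal surface $\Sigma$ are joined by many catenoidal necks. In the symmetric examples the necks may fill out $\Sigma$ \cite{KY10}, or they may line up along curves \cite{Kap17,KM19,KM23,KM24}. Building on \cite{KM23}, Chu and Stern \cite{ChS25} showed that suitable critical points of a Coulomb-type energy produce doublings. By minimizing that energy they doubled every two-sided minimal surface of index one in a generic $3$-manifold, with necks distributed according to a diffuse equilibrium measure. They proposed looking for further doublings, of smaller area, by min-max methods.

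Here we ask which neck distributions are possible at all. We find a necessary condition satisfied by every sequence converging to $2\Sigma$, whether or not it was built by gluing. We then show that for distributions on closed curves the condition is generically sufficient, and we solve it.

Throughout, $\Sigma$ is a closed, connected, two-sided, embedded minimal surface in a closed $3$-manifold $(N,g)$, with Jacobi operator
$$J=d^*d-V,\qquad V=|A|^2+\Ric(\nu,\nu).$$
When $\Sigma$ is nondegenerate, $G$ denotes the Green's function of $J$, and a probability measure $\mu$ on $\Sigma$ has \emph{energy} and \emph{height function}
$$\cE(\mu)=\iint G\,d\mu\, d\mu,\qquad w_\mu(x)=-\int G(x,y)\,d\mu(y).$$
We call $\mu$ \emph{critical} if $\cE$ is stationary at $\mu$ under all flows of $\Sigma$ (Definition \ref{def:crit}). Let $t$ be the signed distance to $\Sigma$, and let $ds$ denote length measure. To a closed embedded minimal surface $M$ near $\Sigma$ we associate
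$$\eps(M)=\max_M|t|,\qquad \mu_M=|\nabla^Mt|\,ds\lfloor_{M\cap\Sigma},\qquad n(M)=\chi(\Sigma)-\tfrac12\chi(M).$$
If $M$ is a doubling with necks of waist $\tau_i$ at points $p_i$, then $n(M)$ is the number of necks and the flux measure $\mu_M$ is close to $2\pi\sum\tau_i\delta_{p_i}$.

\begin{thm}\label{thm:structure}
Let $\Sigma$ be nondegenerate, and let $M_j$ be any closed embedded minimal surfaces with $M_j\to2\Sigma$ as varifolds. Then $\mu_{M_j}(\Sigma)$ is comparable to $\eps(M_j)$. Pass to a subsequence along which $\mu_{M_j}/\mu_{M_j}(\Sigma)$ converges weakly to $\mu$. Then $\mu$ is critical, $w=w_\mu$ is nonnegative, and the following hold.
\begin{enumerate}
\item The function $w$ is Lipschitz and $|\nabla w|$ has a continuous representative. Setting $Z=\{|\nabla w|=0\}$, there is a smooth, properly embedded, possibly empty curve $\Gamma\subset\Sigma\setminus Z$, along which $w$ is locally constant, such that
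$$\mu=Vw\,dA\lfloor_Z+2|\nabla w|\,ds\lfloor_\Gamma.$$
\item The topology of $M_j$ satisfies
\begin{equation}\label{eq:genus}
\liminf_{j\to\infty}\frac{2\pi\, n(M_j)}{|\log\eps(M_j)|}\geq\int_\Sigma V+\int_{\{w>0\}}|\nabla\log w|^2.
\end{equation}
\end{enumerate}
\end{thm}

We call any limit $\mu$ obtained in this way a \emph{neck measure} of $\Sigma$. Curves are allowed to be disconnected.

\begin{cor}\label{cor:rigid}
Let $\Sigma$ be nondegenerate with $V>0$. Then a neck measure either equals $V\,dA/\int V$ or gives positive mass to a smooth curve. In particular, if $\Sigma$ has index at least two, no minimizer of $\cE$ is a neck measure.
\end{cor}

Thus, when $V>0$, the restriction to index one in the minimization scheme of \cite{ChS25} is necessary for embeddedness.

For the converse, let $\mu$ be a probability measure with smooth positive density on a closed embedded curve $\Gamma\subset\Sigma$. Its height function $w$ solves $Jw=0$ off $\Gamma$. We say that $\mu$ is \emph{balanced} if
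\begin{equation}\label{eq:balanced}
w\geq0\text{ on }\Sigma,\qquad w\text{ is locally constant on }\Gamma,\qquad\partial_+w=\partial_-w\text{ on }\Gamma,
\end{equation}
where $\partial_\pm$ are the derivatives along the two conormals pointing away from $\Gamma$.

\begin{thm}\label{thm:realize}
For a $C^\infty$-generic metric on $N$, the following holds for every $\Sigma$. A probability measure $\mu$ with smooth positive density on a closed embedded curve is a neck measure if and only if it is balanced.

Suppose that $\mu$ is balanced with $w=w_\mu>0$, and set $\ell=(\int w^{-1}d\mu)^{-1}$. Then $\mu$ is the neck measure of a sequence of embedded doublings $M_j$, with $n_j\to\infty$ catenoidal necks at points $p_i^j$, such that
$$\frac1{n_j}\sum_i\delta_{p_i^j}\rightharpoonup\frac{\ell\mu}{w},\qquad\frac{\log(2\area(\Sigma)-\area(M_j))}{n_j}\to-4\pi\ell,$$
and equality holds in \eqref{eq:genus}.
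\end{thm}

``Generic'' means comeager. Our last theorem shows that balanced measures exist in abundance.

\begin{thm}\label{thm:exist}
Let $\Sigma$ be nondegenerate with $V>0$. Then there are balanced measures $\mu_k$, on smooth closed embedded curves $\Gamma_k$, whose height functions are positive and equal a constant $\ell_k$ on $\Gamma_k$. The numbers $\ell_k$ increase strictly to $1/\int V$, and $\mu_k\rightharpoonup V\,dA/\int V$.
\end{thm}

\begin{cor}\label{cor:ricci}
For a generic metric of positive Ricci curvature, every $\Sigma$, of any Morse index, is the limit of infinitely many families of embedded doublings with necks concentrating on smooth closed curves. The area deficits of these families have pairwise distinct exponential rates.
\end{cor}

For index one and $V>0$, the doublings of \cite{ChS25} have rate $-4\pi/\int V$. The rates $-4\pi\ell_k$ are larger, so the new doublings have smaller area for a given large genus.

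\subsection{Main ideas: the structure theorem}
Criticality of $\mu$ should be the limit of the first variation formula for vector fields parallel to $\Sigma$. That formula is quadratic in the slope of $M_j$, and a definite fraction of the Dirichlet energy of $t$ is in general lost in the limit. We must therefore identify the lost energy without knowing what the necks look like.

We do this by comparing $|t|$ with the potential $\zeta$ of the flux measure, mollified at the scale $\eps=\eps(M_j)$. At that scale $M_j$ looks like a pair of parallel planes, which gives $|t|=\zeta+o(\eps)$ uniformly. An energy comparison improves this to an $o(\eps)$ estimate in $W^{1,2}(M_j)$. The stress of $M_j$ is then that of $\zeta$, up to an error $o(\eps^2)$. Since $J\zeta$ has a sign, the symmetrization of Delort and Schochet \cite{Del91,Sch95} lets us pass to the limit. No classification of minimal surfaces of density two (cf.\ \cite{Bi26}) is needed.

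Critical measures are familiar from Ginzburg--Landau theory \cite{SS07} and from rational approximation, where the last condition in \eqref{eq:balanced} is Stahl's $S$-property \cite{MR11}; see also \cite{GH26}. The passage from criticality to the formula in Theorem \ref{thm:structure}(1) is Rodiac's theorem \cite{Rod19}, adapted to a variable potential.

\subsection{Main ideas: realization and existence}
Equally spaced necks on a balanced curve are in equilibrium only up to an error of order $n^{-1}\log n$. The free boundary problem may be degenerate, and sliding all the necks along the curve costs almost nothing, so we do not try to correct their positions. Instead we adjust their sizes and the potential $V$. This removes the error to all orders, because the only obstruction vanishes by a conservation law. Localized conformal changes of the kind used in \cite{ChS25} then make the configuration exactly critical and nondegenerate. A Baire argument, modeled on the use of Ma\~n\'e's ergodic closing lemma \cite{Man82}, gives Theorem \ref{thm:realize}.

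For Theorem \ref{thm:exist} we write $w=\lambda+|v|$, which turns \eqref{eq:balanced} into the two-phase unstable obstacle problem $Jv=\lambda V\sgn v$. Nodal sets in this problem can be singular \cite{ST18}. Following the observation of Monneau and Weiss \cite{MW07} that cross singularities of the one-phase problem are unstable, we show that min-max solutions have no singular points.

\subsection{Discussion and future directions}
Theorems \ref{thm:structure} and \ref{thm:realize} stop short of a full characterization of neck measures. We do not realize critical measures whose curves cross or have endpoints, nor those with both a diffuse and a singular part. As in \cite{ChS25}, the existence statements concern generic metrics and a subsequence of neck numbers. It would also be interesting to know whether equality holds in \eqref{eq:genus} whenever $w>0$.

\subsection{Organization}
Section \ref{sec:prelim} treats critical measures and recalls the doubling theorem. Theorem \ref{thm:structure} and Corollary \ref{cor:rigid} are proved in Section \ref{sec:structure}, Theorem \ref{thm:exist} in Section \ref{sec:exist}, and Theorem \ref{thm:realize} in Section \ref{sec:realize}. The Appendix contains a quadrature estimate for the Green's function.

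\section{Critical measures and the interaction energy}\label{sec:prelim}

Let $h$ be the metric of $\Sigma$, let $\Delta=-d^*d$, and let $Q(f)=\int|\nabla f|^2-Vf^2$. We assume that $J$ is invertible. The Robin function $R=G+\frac1{2\pi}\log d$ is $C^1$ near the diagonal, and $|\nabla^kG|\leq C_kd^{-k}$ for $k\geq1$ \cite[Lemma 2.1]{ChS25}.

\subsection{Critical measures}
For a smooth vector field $X$ on $\Sigma$, the kernel
$$K_X(x,y)=\langle X(x),\nabla^xG(x,y)\rangle+\langle X(y),\nabla^yG(x,y)\rangle$$
is bounded, and it is continuous off the diagonal. Hence $\mu\mapsto\iint K_X\,d\mu\,d\mu$ is weakly continuous at every nonnegative measure without atoms.

\begin{definition}\label{def:crit}
A probability measure $\mu$ without atoms is \emph{critical} if $\iint K_X\,d\mu\,d\mu=0$ for every $X$.
\end{definition}

If $\mu$ has a smooth density and $Jw=-\mu$, integration by parts gives
\begin{equation}\label{eq:stress}
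\int_\Sigma|\nabla w|^2\dv X-2\langle\nabla_{\nabla w}X,\nabla w\rangle-w^2\dv(VX)=-\iint K_X\,d\mu\,d\mu.
\end{equation}
Smoothing by the heat flow extends this to every $\mu\geq0$ with $w\in W^{1,2}$.

We will twice use the following standard fact.
\begin{itemize}
\item[$(*)$] If $v\in C^{1,\alpha}$ solves $Jv=cV\sgn v$ for a constant $c$, then $\{v=0\}$ is a smooth curve near each of its points where $\nabla v\neq0$.
\end{itemize}
Indeed, use $v$ as a coordinate \cite{KNS78} and write the level sets as $x_2=\psi(x_1,v)$. Then $\psi$ solves a quasilinear elliptic equation whose only discontinuity is in the independent variable $v$. Difference quotients show that all $x_1$-derivatives of $\psi$ are $C^{1,\alpha}$.

\begin{prop}[cf.\ \cite{Rod19}]\label{prop:reg}
If $\mu$ is critical and $w=w_\mu\in W^{1,2}\cap L^\infty$, then conclusion (1) of Theorem \ref{thm:structure} holds, and $\partial_+w=\partial_-w$ on $\Gamma$.
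\end{prop}

\begin{proof}
Work in an isothermal chart and absorb the conformal factor into $V$, so that $4\bar\partial w_z=\mu-Vw$. For $\Psi=w_z^2$, the vanishing of \eqref{eq:stress} says that
$$\bar\partial\Psi=-\tfrac12Vww_z.$$
Thus $\Psi\in W^{1,2}_{\rm loc}$, so $w_z\in L^p_{\rm loc}$, and then $\Psi\in W^{1,p}_{\rm loc}$, for all $p<\infty$. In particular $|\nabla w|$ is continuous.

Near a point with $\Psi\neq0$, write $w_z=\sigma\xi$, where $\xi\in W^{1,p}$ is a square root of $\Psi$ and $\sigma=\pm1$. Then $4\bar\partial\xi=-\sigma Vw$, and the product rule gives $4\bar\partial\sigma=\mu/\xi$. So $D\sigma$ is $\mu$ times a continuous, nonvanishing vector field pointing along $\bar\xi$. It follows that $\sigma$ is nondecreasing in an open cone of directions. Hence $\mu$ vanishes near the point or is carried by a Lipschitz graph separating $\{\sigma=1\}$ from $\{\sigma=-1\}$. The normal of the graph is parallel to $\nabla w=\pm2\bar\xi$, so $w$ equals a constant $c$ along it. The function $v=\sigma(w-c)$ has $v_z=\xi$ and $\sgn v=\sigma$, and it solves $Jv=cV\sgn v$. By $(*)$ the graph is smooth. Since $w=c+|v|$, the conormal derivatives agree and $\mu=2|\nabla w|\,ds$ there.

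It remains to find $\mu$ on $Z$. For $\delta>0$, the area form of $\mathbb C$ weighted by $(|\cdot|+\delta)^{-1}$ has a rotationally symmetric primitive of norm at most $1$. Pulling it back by $\Psi$ and integrating by parts against a cutoff $\chi\geq0$ gives
$$\int\chi\,\frac{|\partial\Psi|^2-|\bar\partial\Psi|^2}{|\Psi|+\delta}\leq C\int|\nabla\chi||\nabla\Psi|.$$
Since $|\bar\partial\Psi|^2\leq C|\Psi|$, we conclude that $1_{\{\Psi\neq0\}}|\nabla\Psi|^2/|\Psi|$ is locally integrable. Let $\Theta_\delta=\theta(|\Psi|/\delta)$, where $\theta$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Then
$$4\bar\partial(\Theta_\delta w_z)=\Theta_\delta(\mu-Vw)+O\big(1_{\{\delta<|\Psi|<2\delta\}}|\Psi|^{-1/2}|\nabla\Psi|\big).$$
As $\delta\to0$, the left side tends to $\mu-Vw$ and the error tends to zero in $L^1$. So the measure $\mu-Vw\,dA$ vanishes on $Z$.
\end{proof}

\subsection{The doubling theorem}
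For distinct points $\bp=(p_1,\dots,p_n)$ and positive weights $\btau=(\tau_1,\dots,\tau_n)$, the energy of \cite{ChS25} is
$$\cH(\bp,\btau)=\sum_{i\neq j}\tau_i\tau_jG(p_i,p_j)+\sum_i\tau_i^2R(p_i,p_i)+\sum_i\frac{\tau_i^2}{4\pi}\Big(1-2\log\frac{\tau_i}2\Big).$$
Let $\bar\tau$ be the mean of the weights and let $\delta(\bp)=\frac1{20}\min_{i\neq j}d(p_i,p_j)$. Let $S_\btau$ be the linear map that divides the $i$th position component of a tangent vector by $\tau_i$ and fixes the weight components.

\begin{definition}\label{def:adm}
A critical point $(\bp,\btau)$ of $\cH$ is \emph{admissible} if:
\begin{enumerate}
\item $n^{-1}<\tau_i/\bar\tau<n$ for all $i$, and $\bar\tau<n^{-100000}$;
\item $\delta(\bp)>\bar\tau^{1/100000}$;
\item all eigenvalues of $S_\btau D^2\cH(\bp,\btau)S_\btau$ exceed $\bar\tau^{1/1000}$ in modulus;
\item the second Dirichlet eigenvalue of $J$ on $\Sigma\setminus\bigcup_iB_{\sigma_i/3}(q_i)$ is positive whenever $\max_id(p_i,q_i)+\bar\tau^{-1}\max_i|\sigma_i-\tau_i|\leq\delta(\bp)^3$.
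\end{enumerate}
\end{definition}

\begin{thm}[{\cite[Theorems 2.5 and 3.5, Lemma 3.3]{ChS25}}, based on \cite{KM23}]\label{thm:CS}
Let $\Sigma$ be nondegenerate and unstable. For $n$ large, each admissible critical point gives a closed embedded minimal surface $M$ with $n(M)=n$. It consists of two graphs on opposite sides of $\Sigma$, joined by $n$ necks. As $n\to\infty$, the $i$th neck is a small perturbation of a catenoid of waist $(1+o(1))\tau_i$ centered at a point of $\Sigma$ within $o(1)$ of $p_i$. Moreover $M\to2\Sigma$, and
$$2\area(\Sigma)-\area(M)=(\pi+o(1))\sum_i\tau_i^2.$$
\end{thm}

In particular $M\cap\Sigma$ consists of $n$ small loops, and the $i$th has $\mu_M$-measure $(2\pi+o(1))\tau_i$.

\section{Proof of Theorem \ref{thm:structure}}\label{sec:structure}

\subsection{Set-up}
Write $M=M_j$, $\eps=\eps(M)$ and $m=\mu_M(\Sigma)$. All $o(\cdot)$ terms refer to $j\to\infty$ and are uniform in the points involved. The monotonicity formula gives $\eps\to0$, so we may use Fermi coordinates $g=dt^2+h_t$, with projection $\Pi$ onto $\Sigma$. Functions and vector fields on $\Sigma$ are extended to be independent of $t$. We have $dA_{h_t}=a\,dA_h$, where $a=1-\frac12Vt^2+O(|t|^3)$.

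Split the unit normal of $M$ as $\nu'+\nu_t\partial_t$, and put $e=|\nu'|=|\nabla^Mt|$. On a minimal surface the Laplacian of an ambient function is the tangential trace of its Hessian. Hence
\begin{align}
\Delta_Mt&=-Vt+O(t^2+e^2),\qquad\Delta_M|t|=2\mu_M-V|t|+O(t^2+e^2),\label{eq:lapt}\\
\Delta_Mf&=\Delta f+O\big((|t|+e^2)|\nabla^2f|+(|t|+e)|\nabla f|\big)\quad\text{for }f\in C^2(\Sigma).\label{eq:lapf}
\end{align}

Let $C(x,r)=M\cap\Pi^{-1}(B_r(x))$. By monotonicity, $\area C(x,r)\leq Cr^2$ for $r\geq\eps$, and the density ratios of $M$ in balls of radius $o(1)$ are at most $2+o(1)$. Allard's compactness theorem and the constancy theorem therefore give the following.
\begin{itemize}
\item[$(**)$] Dilate the $M_j$ by factors tending to infinity, and suppose that afterwards $\int e^2\to0$ on compact sets. Then a subsequence converges, as varifolds and locally in Hausdorff distance, to a sum of at most two horizontal planes counted with multiplicity.
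\end{itemize}

Testing the first equation in \eqref{eq:lapt} with $t\chi^2$ gives $\int_Me^2\chi^2\leq C\int_Mt^2(\chi^2+|\nabla\chi|^2)$. Test the second with $\chi^2$. Taking $\chi=1$, or a logarithmic cutoff between the radii $r$ and $\sqrt r$, we get
\begin{equation}\label{eq:basic}
\int_Me^2\leq C\eps^2,\quad m\leq C\eps,\quad\int_{C(x,r)}e^2\leq\frac{C\eps^2}{|\log r|},\quad\mu_M(B_r(x))\leq\frac{C\eps}{|\log r|^{1/2}}
\end{equation}
for small $r\geq\eps$. Splitting the integrals at $d=\sqrt\eps$, where $d=d(x,\cdot)$, we deduce
\begin{equation}\label{eq:weights}
\int_M\frac{e^2}{(\eps+d)^2}=o(1),\qquad\int\frac{d\mu_M}{\eps+d}=o(1).
\end{equation}

Green's identity on $M$, together with \eqref{eq:lapt} and \eqref{eq:lapf}, gives
\begin{equation}\label{eq:green}
\int_Mt\,Jf=O(\mathrm{Err}(f)),\qquad\int_M|t|\,Jf=-2\int f\,d\mu_M+O(\mathrm{Err}(f)),
\end{equation}
where
$$\mathrm{Err}(f)=\eps^2\sup|f|+\eps\int_M(\eps+e^2)|\nabla^2f|+(\eps+e)|\nabla f|.$$
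Since $\Delta_Mt^2\geq-Ct^2$, the mean value inequality gives $\eps^2\leq C\int_Mt^2$, and so $\int_M|t|\geq\eps/C$. Taking $f=J^{-1}1$ in \eqref{eq:green} now shows that $m\geq\eps/C$. Thus $m$ is comparable to $\eps$, and by \eqref{eq:basic} the limit $\mu$ has no atoms.

\subsection{The height is the potential of the flux}
Fix a smooth radial probability density $\kappa$ on $\R^2$, supported in the unit disk. Put
$$k_x=\eps^{-2}\kappa(d(x,\cdot)/\eps),\qquad\tilde\mu=\int k_y\,d\mu_M(y),\qquad\zeta=-J^{-1}\tilde\mu.$$
Then $\int_\Sigma k_x=1+O(\eps^2)$, and $\tilde\mu/m\rightharpoonup\mu$. The functions $f_x=J^{-1}k_x$ satisfy
$$|f_x|\leq C|\log\eps|,\qquad|\nabla^if_x|\leq\frac C{(\eps+d)^i}\quad(i=1,2),\qquad|f_x(y)-f_y(x)|\leq\frac{C\eps}{\eps+d(x,y)}.$$
Since $\zeta=-\int f_y\,d\mu_M(y)$, \eqref{eq:weights} gives
\begin{equation}\label{eq:lip}
\sup|\nabla\zeta|=o(1).
\end{equation}

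\begin{lem}\label{lem:C0}
On $M$ we have $|t|=\zeta+o(\eps)$, and on $\Sigma$ we have $-o(\eps)\leq\zeta\leq C\eps$. For each fixed $\chi\in C^1(\Sigma)$,
\begin{equation}\label{eq:L2}
\int_M\chi t^2=2\int_\Sigma\chi\zeta^2+o(\eps^2).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:weights}, $\mathrm{Err}(f_x)=o(\eps)$ and $-\int f_x\,d\mu_M=\zeta(x)+o(\eps)$. So \eqref{eq:green} becomes
\begin{equation}\label{eq:avg}
\int_Mt\,k_x=o(\eps),\qquad\int_M|t|\,k_x=2\zeta(x)+o(\eps).
\end{equation}
This gives the bounds on $\zeta$.

Let $z\in M$, and dilate by $1/\eps$ about $x=\Pi(z)$. By \eqref{eq:basic}, $(**)$ applies. The first equation in \eqref{eq:avg} says that the heights of the limit planes add up to zero. The limit is therefore a single plane at height $0$ or two planes at opposite heights, and it contains the limit of $z$. In either case the second equation in \eqref{eq:avg} gives $|t(z)|=\zeta(x)+o(\eps)$.

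Finally, $\chi\zeta$ oscillates by $o(\eps)$ on disks of radius $\eps$. Hence, up to $o(\eps^2)$,
$$\int_M\chi t^2=\int_M\chi\zeta|t|=\int_\Sigma\chi(x)\zeta(x)\Big(\int_M|t|\,k_x\Big)dA(x)=2\int_\Sigma\chi\zeta^2.\qedhere$$
\end{proof}

\begin{lem}\label{lem:H1}
We have $Q(\zeta)=o(\eps^2)$ and $\int_M|\nabla^M(|t|-\zeta)|^2=o(\eps^2)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:C0} and \eqref{eq:lip}, $\zeta=o(\eps)$ within distance $\eps$ of $M\cap\Sigma$. Thus $Q(\zeta)=-\int\zeta\tilde\mu=o(\eps^2)$.

The measure $\Delta_M|t|$ has total variation $O(\eps)$, so Lemma \ref{lem:C0} also gives $\int_M\langle\nabla^M|t|,\nabla^M(|t|-\zeta)\rangle=o(\eps^2)$. Therefore
\begin{equation}\label{eq:diff}
\int_M|\nabla^M(|t|-\zeta)|^2=\int_M|\nabla^M\zeta|^2-\int_Me^2+o(\eps^2).
\end{equation}
By \eqref{eq:lapt} and \eqref{eq:L2}, up to $o(\eps^2)$,
$$\int_Me^2=\int_MVt^2=2\int_\Sigma V\zeta^2=2\int_\Sigma|\nabla\zeta|^2.$$

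To bound the other term, set $Y(x)=\int(\eps+d(x,y))^{-2}d\mu_M(y)$. Then $|\nabla\zeta|\leq|\nabla\zeta(x)|+C\eps Y(x)$ on $B_\eps(x)$, and by \eqref{eq:weights}
$$\int_\Sigma Y^2\leq C\iint\frac{d\mu_M(y)\,d\mu_M(y')}{\eps(\eps+d(y,y'))}=o(1).$$
Since $\int_Mk_x\leq2+o(1)$ by $(**)$, we obtain
\begin{align*}
\int_M|\nabla^M\zeta|^2&\leq(1+o(1))\int_\Sigma\big(|\nabla\zeta(x)|+C\eps Y(x)\big)^2\Big(\int_Mk_x\Big)dA(x)\\
&\leq2\int_\Sigma|\nabla\zeta|^2+o(\eps^2).
\end{align*}
So the right side of \eqref{eq:diff} is at most $o(\eps^2)$.
\end{proof}

By the two lemmas, $\zeta/m$ is bounded in $W^{1,2}\cap L^\infty$. Its weak limit is $w=w_\mu$, so $w\in W^{1,2}\cap L^\infty$ and $w\geq0$. Lemma \ref{lem:H1} and \eqref{eq:lip} also show that
\begin{equation}\label{eq:steep}
\int_{\{e>\delta\}}e^2=o(\eps^2)\qquad\text{for each fixed }\delta>0.
\end{equation}

\subsection{Holes and folds}
Let $\theta(x)$ be the number of points of $M$ over $x\in\Sigma$.

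\begin{lem}\label{lem:count}
We have $\int_\Sigma|\theta-2|=o(\eps^2)$.
\end{lem}

\begin{proof}
We follow the Lipschitz approximation arguments of \cite{All72,Alm00}. Let $B$ be the set of $z\in M$ such that the mean of $e^2$ over $M\cap B_\rho(z)$ exceeds $\delta^2$ for some $\rho>0$. By the maximal inequality and \eqref{eq:steep}, we can let $\delta=\delta_j\to0$ so slowly that $\area(B)=o(\eps^2)$.

First, for large $j$ no fiber of $\Pi$ contains three points of $M\setminus B$. Suppose that one does, and label them so that $z_1,z_2$ are the closest pair. The statement $(**)$ applies to any dilation about $z_1$. At the scale $d(z_1,z_2)$ it produces two distinct planes. If $d(z_1,z_3)$ is comparable to this scale, there is a third plane, which is impossible. Otherwise dilate at the scale $d(z_1,z_3)$. By monotonicity the plane through $z_1$ now has multiplicity two, and another plane passes through $z_3$. This is again impossible. The area formula gives $\int(\theta-2)_+\leq C\area(B)$.

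Next, we claim that there is $\eta>0$ with the following property for large $j$. If $x\notin\Pi(B)$ and $\theta(x)\leq1$, then $\area(B\cap C(x,2r))\geq\eta r^2$ for some $r>0$.

The ratio $\alpha(r)=\area C(x,r)/\pi r^2$ is less than $5/4$ for very small $r$, and it tends to $2$ at radii tending to zero sufficiently slowly with $j$. Let $r=o(1)$ be the infimum of the radii with $\alpha\geq3/2$. If the claim fails, then $\area(B\cap C(x,2r))=o(r^2)$ along some sequence. By the first step, $C(x,2r)$ then has area $O(r^2)$, and $\int_{C(x,2r)}e^2=o(r^2)$. The lower density bound shows that $C(x,3r/2)$ is covered by boundedly many balls of radius $r$. After dilation by $1/r$, a subsequence of these pieces converges to horizontal disks with integer multiplicities. So $\alpha(sr)$ converges to one and the same integer, uniformly for $s$ near $1$. This contradicts the choice of $r$.

By the claim and the Vitali covering lemma, $\area\{\theta\leq1\}\leq C\area(B)$.
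\end{proof}

\subsection{Criticality}
Let $X$ be a smooth vector field on $\Sigma$. Along $M$,
$$\dv_MX=\dv X-\tfrac12t^2X(V)-\langle\nabla_{\nu'}X,\nu'\rangle+O(\eps^3+\eps e^2).$$
The Jacobian of $\Pi|_M$ is $|\nu_t|/a$, and $1-|\nu_t|/a=1-|\nu_t|-\frac12Vt^2+O(\eps^3+\eps^2e^2)$. Stationarity of $M$ therefore gives
$$0=\int_\Sigma\theta\dv X+\int_M\Big[(1-|\nu_t|)\dv X-\langle\nabla_{\nu'}X,\nu'\rangle-\tfrac12t^2\dv(VX)\Big]+O(\eps^3).$$
The first integral is $o(\eps^2)$ by Lemma \ref{lem:count}.

The horizontal part of $\nabla^M|t|$ is $\pm\nu_t\nu'$, and $\int_Me^4=o(\eps^2)$ by \eqref{eq:steep}. So Lemma \ref{lem:H1} and \eqref{eq:lip} give
$$\nu'\otimes\nu'=\nabla\zeta\otimes\nabla\zeta,\qquad1-|\nu_t|=\tfrac12|\nabla\zeta|^2,$$
up to errors $o(\eps^2)$ in $L^1(M)$. The push-forward of the area measure of $M$ differs from $2\,dA$ by a measure of mass $O(\eps^2)$. Using \eqref{eq:lip} and \eqref{eq:L2}, we arrive at
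$$\int_\Sigma|\nabla\zeta|^2\dv X-2\langle\nabla_{\nabla\zeta}X,\nabla\zeta\rangle-\zeta^2\dv(VX)=o(\eps^2).$$
By \eqref{eq:stress}, $\iint K_X\,d\tilde\mu\,d\tilde\mu=o(m^2)$. Since $\tilde\mu/m\rightharpoonup\mu$ and $\mu$ has no atoms, $\mu$ is critical. Proposition \ref{prop:reg} now gives conclusion (1).

\subsection{The genus bound}
Put $L=|\log\eps|$. To prove \eqref{eq:genus}, we may pass to a subsequence realizing the lower limit and assume that $n(M)\leq CL$.

By Gauss--Bonnet, $\int_M|A_M|^2\leq CL$. Call $z\in M$ \emph{bad} if the total curvature in $B_{2\eps}(z)$ exceeds the threshold of the Choi--Schoen estimate \cite{CS85}. Near any other point $|A_M|\leq C/\eps$, and so $e=o(1)$ at that point by \eqref{eq:basic}. The $\eps$-neighborhood of the projection of the bad points is covered by $CL$ disks of radius $C\eps$. Merging disks that meet, we cover it by disjoint closed disks of total radius at most $C\eps L$. Over their complement $\Pi|_M$ is a covering, of degree two by Lemma \ref{lem:count}. So there $M$ consists of two graphs $u_1<u_2$ with gradients $o(1)$.

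Over each disk $M$ has one or two components, since a small ball contains no closed minimal surface. If there are two, each has one boundary circle and so projects onto the disk. By $(**)$, each then has multiplicity one at scale $\eps$, and Allard's theorem gives $e=o(1)$ at the bad points as well. The two graphs thus extend across such a disk, and we discard it. Over each remaining disk $M$ has Euler characteristic at most $0$, so at most $n(M)$ disks remain.

Let $\chi$ be the minimum of logarithmic cutoffs around the remaining disks, rising from $0$ at radius $C\eps L$ to $1$ at radius $1/L$. Then $\chi\to1$ in measure, and
$$\int|\nabla\chi|^2\leq(1+o(1))\,2\pi n(M)/L.$$
Subtracting the minimal surface equations for $u_1$ and $u_2$, we find that $v=u_2-u_1>0$ is a weak solution for a symmetric form
$$\int\mathsf a(\nabla\phi,\nabla\psi)+\langle\mathsf b,\nabla(\phi\psi)\rangle-\mathsf c\,\phi\psi,$$
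with $(\mathsf a,\mathsf b,\mathsf c)\to(h,0,V)$ uniformly. Testing with $\chi^2/v$ gives
$$\int|\chi\nabla\log v-\nabla\chi|^2+\int V\leq\frac{2\pi n(M)}L+o(1).$$

We have $\nabla\chi\rightharpoonup0$ in $L^2$. Let $\xi$ be a weak limit of $\chi\nabla\log v$. The proof of Lemma \ref{lem:C0} shows that $v=2\zeta+o(\eps)$, so $v/2m\to w$ boundedly and in measure. Passing to the limit in $\nabla(\chi v)=v(\nabla\chi+\chi\nabla\log v)$ gives $\nabla w=w\xi$. Lower semicontinuity now gives \eqref{eq:genus}, and Theorem \ref{thm:structure} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor:rigid}]
Suppose that $\Gamma$ is empty. Integrating $Jw=-\mu$ gives $\int_\Sigma Vw=\int_ZVw$. So $w$ vanishes on the open set $\Sigma\setminus Z$, which must then be empty. Thus $w$ is constant and $\mu=V\,dA/\int V$. If the index is at least two, every minimizer of $\cE$ has bounded density and differs from this measure \cite[\S4.4]{ChS25}.
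\end{proof}

\section{Min-max construction of balanced measures}\label{sec:exist}

In this section $V>0$, and we prove Theorem \ref{thm:exist}.

\subsection{Approximate solutions}
For small $\delta>0$, let $F_\delta(s)=\sqrt{s^2+\delta^2}-\delta$ and
$$\mathcal S_\delta=\Big\{v\in W^{1,2}(\Sigma):\int VF_\delta(v)=1\Big\}.$$
This is a smooth symmetric hypersurface that meets each ray from the origin once. Since $F_\delta\leq sF_\delta'\leq|s|\leq F_\delta+\delta$, both $\int V|v|$ and $\int VvF_\delta'(v)$ lie in $[1,1+C\delta]$ on $\mathcal S_\delta$. By the $L^1$ bound and Rellich's theorem, $Q$ is coercive on $\mathcal S_\delta$ and satisfies the Palais--Smale condition there.

Let $c_{k,\delta}$ be the infimum of $\max Q\circ\phi$ over continuous odd maps $\phi:S^{k-1}\to\mathcal S_\delta$. Using a fixed $k$-dimensional subspace, we see that $c_{k,\delta}\leq C_k$. By the Borsuk--Ulam theorem, the image of every $\phi$ contains a function orthogonal to the first $k-1$ eigenfunctions of $J$. So $c_{k,\delta}\geq\lambda_k(J)/C>0$ for large $k$.

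By \cite{LS88} or \cite[Chapter 10]{Gho93}, there is a critical point $v_\delta$ at the level $c_{k,\delta}$ with Morse index at most $k-1$. It solves $Jv_\delta=\lambda_\delta VF_\delta'(v_\delta)$, with $\lambda_\delta=(1+O(\delta))c_{k,\delta}$, and the form
\begin{equation}\label{eq:second}
\phi\mapsto Q(\phi)-\lambda_\delta\int VF_\delta''(v_\delta)\phi^2
\end{equation}
has index at most $k$ on $W^{1,2}(\Sigma)$.

Along a sequence $\delta\to0$ we have $\lambda_\delta\to\lambda\geq\lambda_k(J)/C$, and $v_\delta\to v$ in $C^1$ and weakly in each $W^{2,p}$. The functions $\beta_\delta=F_\delta'(v_\delta)$ converge weakly to some $\beta$, and
$$Jv=\lambda V\beta,\qquad\int V|v|=1.$$
Clearly $\beta=\sgn v$ where $v\neq0$. Since $Jv=0$ almost everywhere on $\{v=0\}$, we have $\beta=0$ there.

\subsection{Regularity of the nodal set}

\begin{lem}\label{lem:nodal}
The gradient of $v$ does not vanish on $\{v=0\}$.
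\end{lem}

\begin{proof}
\emph{Step 1.} Suppose that $v$ and $\nabla v$ vanish at $x_0$, and use isothermal coordinates centered there. We claim that one of the sets $\{v>0\}$, $\{v<0\}$, $\{v=0\}$ has density tending to $1$ in $B_{r_i}$, for some sequence $r_i\to0$.

Since $\Delta v$ is bounded, $|\nabla v(x)|\leq\omega(|x|)$ with $\omega(r)=Cr|\log r|$. We also have $|\nabla\beta_\delta|=F_\delta''(v_\delta)|\nabla v_\delta|$. So for each small open annulus $U$ around $x_0$,
$$\liminf_{\delta\to0}\int_UF_\delta''(v_\delta)\geq\int_U\frac{d|D\beta|}{\omega(|x|)}.$$
Each such $U$ has a cutoff equal to $1$ on it and supported in its union with the two adjacent dyadic annuli, with $Q$ bounded independently of $U$. If the integral of $d|D\beta|/\omega$ were infinite on every punctured disk, we could therefore find $k+1$ disjointly supported cutoffs on which \eqref{eq:second} is negative for small $\delta$. So the integral is finite on some punctured disk.

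Because $\int_0r\,|(1/\omega)'|\,dr=\infty$, it follows that $|D\beta|(B_{r_i}\setminus\{0\})=o(r_i)$ for some $r_i\to0$. A point is removable for bounded functions of bounded variation in the plane. As $\beta$ takes only the values $0,\pm1$, the Poincar\'e inequality proves the claim.

\emph{Step 2.} The set $\{v=0\}$ has measure zero. Otherwise, since $v\not\equiv0$, continuity gives a coordinate square in which it has density exactly $1/2$. By sliding, each such square contains a square of half the side length with the same property. At the common point of a nested sequence of these squares, both $\{v=0\}$ and its complement have positive lower density. This point is a critical zero of $v$, contradicting Step 1.

\emph{Step 3.} We may now assume that $\{v>0\}$ has density tending to $1$ in $B_{r_i}$. Expanding the Newtonian potential of the bounded function $\Delta v$ gives
$$r_i^{-2}v(r_ix)=P_i(x)+O(1)\quad\text{in }C^{1,\alpha}(B_1),$$
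where the $P_i$ are homogeneous harmonic quadratic polynomials. If the $P_i$ were unbounded, the density would tend to $1/2$ along a subsequence. So the rescaled functions subconverge to some $v_\infty\geq0$ with $v_\infty(0)=0$, and $\Delta v_\infty$ is a negative constant. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
By Lemma \ref{lem:nodal} and $(*)$, $\Gamma=\{v=0\}$ is a smooth closed embedded curve, and
$$J(\lambda+|v|)=-2|\nabla v|\,ds\lfloor_\Gamma.$$
Integrating shows that $2|\nabla v|\,ds\lfloor_\Gamma$ has mass $\lambda\int V+1$. In particular $\Gamma\neq\emptyset$. The normalization $\mu_k$ of this measure is balanced, with
$$w_{\mu_k}=\frac{\lambda+|v|}{\lambda\int V+1},\qquad\frac1{\ell_k}=\int V+\frac1\lambda.$$
As $k\to\infty$ we have $\lambda\to\infty$. So $w_{\mu_k}\to1/\int V$ in $L^1$, and $\mu_k\rightharpoonup V\,dA/\int V$. Along a subsequence, $\ell_k$ is strictly increasing.
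\end{proof}

\section{Proof of Theorem \ref{thm:realize}}\label{sec:realize}

\subsection{Set-up}
Given $u,W\in C^\infty(\Sigma)$, multiply
$$u-\tfrac14(\Delta u+|\nabla u|^2+W)t^2$$
by a fixed cutoff in $t$, and call the result $\rho$. By \cite[\S5.3 and Lemma A.3]{ChS25}, $\Sigma$ is minimal in the metric $g_{u,W}=e^{2\rho}g$, with induced metric $e^{2u}h$ and Jacobi operator $e^{-2u}(J-W)$. For small $W$, its Green's function $G_W$ does not depend on $u$, and its interaction energy is
\begin{equation}\label{eq:conf}
\cH_{u,W}=\cH_{0,W}+\frac1{2\pi}\sum_i\tau_i^2u(p_i).
\end{equation}
Clearly $g_{u,W}\to g$ smoothly when $u,W\to0$ smoothly. The main step is the following closing lemma.

\begin{prop}\label{prop:closing}
Let $\Sigma$ be nondegenerate, and let $\mu$ be balanced with $w=w_\mu>0$. Set $\ell=(\int w^{-1}d\mu)^{-1}$ and $\varpi=\ell\mu/w$. Then there are $u_n,W_n\to0$ in $C^\infty(\Sigma)$ such that, for large $n$, $\cH_{u_n,W_n}$ has an admissible critical point with $n$ points, and
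\begin{equation}\label{eq:data}
\Big(\frac{\sum\tau_i\delta_{p_i}}{\sum\tau_i},\ \frac1n\sum\delta_{p_i},\ \frac{\log\bar\tau}n\Big)\longrightarrow(\mu,\varpi,-2\pi\ell).
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:realize} and Corollary \ref{cor:ricci}, assuming Proposition \ref{prop:closing}]
By White's theorems \cite{Whi91,Whi17}, bumpy metrics are generic. Moreover, the pairs $(g,\Sigma)$ with $\Sigma$ nondegenerate are covered by countably many open sets, each of the form $\{(g,\Sigma_g):g\in\mathcal U\}$ with $\mathcal U$ open and $\Sigma_g$ depending continuously on $g$. For bumpy metrics, the ``only if'' assertion follows from Theorem \ref{thm:structure} and Proposition \ref{prop:reg}.

Let $\mathcal P$ be the space of probability measures on $N$. Fix a countable base for $\mathcal P\times\mathcal P\times\R$ that includes the sets $O'\times\mathcal P\times\R$, with $O'$ in a base for $\mathcal P$. For each chart $\mathcal U$, each basic set $O$ and each $k$, let $\mathcal U(O,k)$ consist of the $g\in\mathcal U$ for which $\Sigma_g$ has an admissible critical point with $n\geq k$ whose triple in \eqref{eq:data} lies in $O$. This set is open, because admissible critical points are nondegenerate and conditions (1)--(4) are open. So its boundary is nowhere dense. Let $g$ be a bumpy metric that lies on none of these countably many boundaries. Such metrics are generic.

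Let $\mu$ be a balanced measure on a minimal surface $\Sigma$ of $g$, and choose a chart containing $(g,\Sigma)$. Testing $Jw=-\mu$ with a positive first eigenfunction shows that $\Sigma$ is unstable.

Suppose first that $w>0$. By Proposition \ref{prop:closing}, $g$ lies in the closure of $\mathcal U(O,k)$ for every $k$ and every $O$ containing $(\mu,\varpi,-2\pi\ell)$. Hence $g\in\mathcal U(O,k)$. So the metric $g$ itself has admissible critical points satisfying \eqref{eq:data} along a sequence $n_j\to\infty$. Theorem \ref{thm:CS} converts them into doublings with the stated flux, neck distribution and area. Since $\eps(M_j)$ is comparable to $\sum\tau_i$, the left side of \eqref{eq:genus} is $1/\ell$. Testing $Jw=-\mu$ with $1/w$ shows that the right side is $1/\ell$ too.

Now suppose only that $w\geq0$. Since $\partial_\pm w>0$, the strong maximum principle gives $w\geq d(\cdot,\Gamma)/C$. By Borel's lemma there is a smooth $\chi\geq0$ with $\chi=1$ and $\nabla\chi=0$ on $\Gamma$, such that $J\chi$ vanishes to infinite order on $\Gamma$. The functions $W_\delta=\delta J\chi/(w+\delta\chi)$ are smooth and tend to $0$ in $C^\infty$ as $\delta\downarrow0$, and $(J-W_\delta)(w+\delta\chi)=-\mu$. So $\mu$ is balanced, with positive height function, in the metric $g_{0,W_\delta}$. By Proposition \ref{prop:closing}, $g$ lies in the closure of $\mathcal U(O'\times\mathcal P\times\R,k)$ whenever $\mu\in O'$. As before, it follows that $\mu$ is a neck measure.

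Corollary \ref{cor:ricci} follows by taking the measures of Theorem \ref{thm:exist}, for which $\ell=\ell_k$.
\end{proof}

The rest of this section proves Proposition \ref{prop:closing}.

\subsection{Equilibrium to all orders}
Let $\Gamma_a$ be the components of $\Gamma$, and let $\Lambda$ be a disjoint union of circles $\Lambda_a=\R/\mathbb Z$. Define locally constant functions $q^0$ and $\vartheta$ on $\Lambda$, with values $\mu(\Gamma_a)$ and $\varpi(\Gamma_a)$ on $\Lambda_a$. Choose a diffeomorphism $\gamma:\Lambda\to\Gamma$ with $\gamma(\Lambda_a)=\Gamma_a$ that pushes the density $q^0$ forward to $\mu$. Then
\begin{equation}\label{eq:level}
w\circ\gamma=\ell q^0/\vartheta.
\end{equation}
Choose integers $n_a=n\varpi(\Gamma_a)+O(1)$ with sum $n$, and set
$$b=e^{-2\pi\ell n},\qquad\eta=n^{-1}\log n.$$

Let $\mathcal I\subset C^\infty(\Sigma)$ be the closed subspace of functions vanishing to infinite order on $\Gamma$. Our unknown is a pair $x=(q,W)\in C^\infty(\Lambda)\times\mathcal I$ near $x^0=(q^0,0)$.

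Given $s\in\Lambda_a$, let $\Lambda(s)$ consist of the points $s+j/n_a$ of $\Lambda_a$, together with the points $j/n_{a'}$ of each other circle $\Lambda_{a'}$. For each $s'\in\Lambda(s)$, place the weight $bq(s')/n(s')$ at $\gamma(s')$, where $n(s')=n_{a'}$ on $\Lambda_{a'}$. With $R_W$ the Robin function of $J-W$, define
\begin{align*}
T_n^0(s)&=\sum_{s'\in\Lambda(s)\setminus\{s\}}\frac{q(s')}{n(s')}G_W(\gamma(s),\gamma(s'))\\
&\qquad+\frac{q(s)}{n_a}\Big[R_W(\gamma(s),\gamma(s))+\ell n+\frac1{2\pi}\log\frac{2n_a}{q(s)}\Big],\\
T_n^1(s)&=\sum_{s'\in\Lambda(s)\setminus\{s\}}\frac{q(s')}{n(s')}\nabla^xG_W(\gamma(s),\gamma(s'))+\frac{q(s)}{n_a}\nabla^xR_W(\gamma(s),\gamma(s)).
\end{align*}
If $p_i=\gamma(s)$ in this configuration, direct differentiation gives
\begin{equation}\label{eq:grad}
\partial_{\tau_i}\cH_{0,W}=2b\,T_n^0(s),\qquad\nabla^{p_i}\cH_{0,W}=2b\tau_i\,T_n^1(s).
\end{equation}
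The energy of the configuration is a periodic function of $s\in\Lambda_a$. Integrating its derivative and using \eqref{eq:grad}, we get the conservation law
\begin{equation}\label{eq:noether}
\int_{\Lambda_a}q\langle T_n^1,\gamma'\rangle+q'\,T_n^0=0\qquad\text{for each }a.
\end{equation}

We regard $T_n(x)=(T_n^0,T_n^1)$ as an element of the Fr\'echet space $\mathcal Y$ of smooth sections of $\R\oplus\gamma^*T\Sigma$. For $f\in C^\infty(\Lambda)$, put
$$P^0f(s)=\int_\Lambda G(\gamma(s),\gamma(\cdot))f,\qquad P^1f(s)=\mathrm{p.v.}\int_\Lambda\nabla^xG(\gamma(s),\gamma(\cdot))f.$$
By the jump relations, $P^1f$ is the average of the two one-sided gradients of the single layer potential. In particular $(P^0f)'=\langle P^1f,\gamma'\rangle$. By \eqref{eq:balanced} and \eqref{eq:level},
\begin{equation}\label{eq:limit}
P^0q^0+\ell q^0/\vartheta=0,\qquad P^1q^0=0.
\end{equation}
Define a continuous linear map $\mathcal L:C^\infty(\Lambda)\times\mathcal I\to\mathcal Y$ by
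$$\mathcal L(f,W)=\big(P^0f+\ell f/\vartheta+\psi\circ\gamma,\ P^1f+\nabla\psi\circ\gamma\big),\qquad\psi=-J^{-1}(Ww).$$
For sequences in a Fr\'echet space, $y_n=O(\eta^r)$ means that $\eta^{-r}y_n$ is bounded. The next lemma is proved in the Appendix.

\begin{lem}\label{lem:quad}
We have $T_n(x^0)=O(\eta)$. If $x_n=x^0+O(\eta)$ and $y_n=O(\eta^r)$ with $r\geq1$, then
$$T_n(x_n+y_n)=T_n(x_n)+\mathcal Ly_n+O(\eta^{r+1}).$$
\end{lem}

\begin{lem}\label{lem:onto}
The range of $\mathcal L$ is the closed subspace $\mathcal Y_0$ of pairs $(Y^0,Y^1)$ with $\int_{\Lambda_a}\langle Y^1,\gamma'\rangle=0$ for all $a$. Every bounded sequence in $\mathcal Y_0$ has a bounded sequence of preimages.
\end{lem}

\begin{proof}
The range is clearly contained in $\mathcal Y_0$. Given $(Y^0,Y^1)\in\mathcal Y_0$, choose $U\in C^\infty(\Lambda)$ with $U'=\langle Y^1,\gamma'\rangle$, and set $f=\vartheta(Y^0-U)/\ell$. The Cauchy data
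$$\psi\circ\gamma=U-P^0f,\qquad\nabla\psi\circ\gamma=Y^1-P^1f$$
are compatible. Solving $J\psi=0$ in formal power series normal to $\Gamma$ and applying Borel's lemma, we find a smooth $\psi$ with these data and with $J\psi\in\mathcal I$. The function $w$ is positive and smooth up to $\Gamma$ from each side. So $W=-J\psi/w$ belongs to $\mathcal I$, and $\mathcal L(f,W)=(Y^0,Y^1)$.

Bounded subsets of $\mathcal Y_0$ are precompact, and compact sets lift to compact sets under a continuous linear surjection of Fr\'echet spaces. This proves the last assertion.
\end{proof}

\begin{lem}\label{lem:formal}
For each $r\geq1$ there are $x_n=x^0+O(\eta)$ with $T_n(x_n)=O(\eta^r)$.
\end{lem}

\begin{proof}
For $r=1$, take $x_n=x^0$. Suppose that $x_n=(q_n,W_n)$ works for $r$. Since $q_n$ is locally constant up to $O(\eta)$, \eqref{eq:noether} gives $\int_{\Lambda_a}\langle T_n^1,\gamma'\rangle=O(\eta^{r+1})$. So $T_n(x_n)$ differs by $O(\eta^{r+1})$ from an $O(\eta^r)$ sequence in $\mathcal Y_0$. Lemma \ref{lem:onto} provides $y_n=O(\eta^r)$ with $T_n(x_n)+\mathcal Ly_n=O(\eta^{r+1})$. By Lemma \ref{lem:quad}, $x_n+y_n$ works for $r+1$.
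\end{proof}

\subsection{Exact criticality}
Fix $r\geq4$, take $x_n=(q_n,W_n)$ from Lemma \ref{lem:formal}, and let $(\bp,\btau)$ be the configuration with parameters $j/n_a$ on every circle. The weights are comparable to $b/n$, and $\delta(\bp)$ is comparable to $1/n$. So \eqref{eq:data} holds, as do items (1) and (2) of Definition \ref{def:adm}.

Let $\lambda\in[0,n^{-r}]$ be a parameter. In normal coordinates $z$ at $p_i$, consider the function
$$-\frac{2\pi b}{\tau_i}T_n^0-\frac{4\pi b}{\tau_i}\langle T_n^1,z\rangle+\lambda|z|^2,$$
with $T_n$ evaluated at $\gamma^{-1}(p_i)$. Cut it off at the scale $\delta(\bp)$, and let $u_n$ be the sum over $i$. By \eqref{eq:conf} and \eqref{eq:grad}, $(\bp,\btau)$ is a critical point of $\cH_{u_n,W_n}$ for every $\lambda$. Moreover,
$$\|u_n\|_{C^k}\leq C_{k,r}\,n^{k+1}\eta^r\to0\qquad\text{for }k\leq r-2.$$
It remains to verify items (3) and (4) for large $n$ and a suitable $\lambda$. Proposition \ref{prop:closing} then follows by letting $r\to\infty$ slowly with $n$.

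Both items rest on the following identity, obtained by testing $Jw=-\mu$ with $f^2/w$:
\begin{equation}\label{eq:ground}
Q(f)+\frac1\ell\int f^2\,d\varpi=\int_\Sigma w^2|\nabla(f/w)|^2\qquad\text{for }f\in W^{1,2}(\Sigma).
\end{equation}
The left side is thus nonnegative, and it vanishes only on multiples of $w$.

\subsection{Item (3) of Definition \ref{def:adm}}
We may compute in $h$-orthonormal frames, since $u_n\to0$. With respect to positions and weights,
$$S_\btau D^2\cH_{u_n,W_n}S_\btau=\begin{pmatrix}\mathsf A+\lambda/\pi&\mathsf B\\ \mathsf B^T&\mathsf C\end{pmatrix}.$$
The matrices $\mathsf A,\mathsf B,\mathsf C$ do not depend on $\lambda$, and their norms are bounded by a power of $n$.

We claim that $\|\mathsf C^{-1}\|\leq\pi$ for large $n$. The entries of $\mathsf C$ are $2G_{W_n}(p_i,p_j)$ off the diagonal and $2\ell n+O(\log n)$ on it. Identify vectors with step functions on $\Gamma$. The corresponding step kernels converge to $G$ in $L^2(\varpi\times\varpi)$. So $\mathsf C/2n-\ell$ converges in operator norm to the compact operator $\mathcal Gf=\int G(\cdot,y)f(y)\,d\varpi(y)$ on $L^2(\varpi)$.

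If $(\ell+\mathcal G)f=0$, then $\phi=J^{-1}(f\varpi)\in W^{1,2}(\Sigma)$ has trace $-\ell f$ and solves $J\phi+\phi\varpi/\ell=0$. By \eqref{eq:ground}, it is a multiple of $w$. Hence all but at most one of the eigenvalues of $\mathsf C/2n$ stay away from zero. On the other hand,
$$\partial_{\tau_i}\cH(\bp,s\btau)=s\,\partial_{\tau_i}\cH(\bp,\btau)-\frac{\tau_i}\pi s\log s.$$
Differentiating at $s=1$ gives $\mathsf C\btau=-\btau/\pi$ at a critical point. So the remaining eigenvalue of $\mathsf C$ is $-1/\pi$, and the claim follows.

The symmetric matrix $\mathsf A-\mathsf B\mathsf C^{-1}\mathsf B^T$ has $2n$ eigenvalues. We can therefore choose $\lambda\in[0,n^{-r}]$ so that $-\lambda/\pi$ is at distance at least $n^{-r-2}$ from all of them. By the Schur complement formula, the inverse of the full matrix is then bounded by a power of $n$. Since $\bar\tau$ decays exponentially, item (3) holds for large $n$.

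\subsection{Item (4) of Definition \ref{def:adm}}
Suppose that item (4) fails for infinitely many $n$, at configurations $(\bq,\bsigma)$. Then there are two-dimensional spaces of functions vanishing on the $h$-disks $B_{\sigma_i/4}(q_i)$, on which $\int|\nabla f|^2-(V+W_n)f^2\leq0$. Their $L^2$-orthonormal bases subconverge, weakly in $W^{1,2}$ and strongly in $L^2$. Let $f_n\rightharpoonup f$ be any fixed linear combination of the basis elements.

The disks $D_i=B_{\delta(\bp)}(q_i)$ are disjoint, and their total area tends to zero. So
$$\liminf\int_{\Sigma\setminus\bigcup D_i}|\nabla f_n|^2\geq\int_\Sigma|\nabla f|^2.$$
Let $\bar f_i$ be the mean of $f_n$ over $\partial D_i$. The capacity of an annulus gives
$$\int_{D_i}|\nabla f_n|^2\geq\frac{(2\pi-o(1))\bar f_i^2}{\log(4\delta(\bp)/\sigma_i)}=(1-o(1))\frac{\bar f_i^2}{\ell n}.$$

Let $\varpi_n$ be the average of the uniform probability measures on the circles $\partial D_i$. Then $\varpi_n\rightharpoonup\varpi$, and $\varpi_n(B_\rho)\leq C\rho$ for all disks $B_\rho$. So the logarithmic potentials converge uniformly, and $\chi\varpi_n\to\chi\varpi$ strongly in $W^{-1,2}$ for smooth $\chi$. Therefore $\frac1n\sum\chi(q_i)\bar f_i\to\int\chi f\,d\varpi$. By duality, $\liminf\frac1n\sum\bar f_i^2\geq\int f^2d\varpi$.

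Altogether, the left side of \eqref{eq:ground} is nonpositive on a two-dimensional space. This contradiction proves item (4), and with it Proposition \ref{prop:closing}. \qed

\appendix
\section{Quadrature for the Green's function}

\begin{proof}[Proof of Lemma \ref{lem:quad}]
Hadamard's parametrix gives $G=U_1\log d+U_2$ near the diagonal, with $U_1,U_2$ smooth. Hence, for $s,s+\sigma\in\Lambda_a$, both $G$ and $\nabla^xG$ at $(\gamma(s),\gamma(s+\sigma))$ have the form
$$A_1(s,\sigma)\log|\sin\pi\sigma|+A_2(s)\cot\pi\sigma+A_3(s,\sigma),$$
with smooth periodic coefficients. This form is preserved by multiplication by a smooth function $f(s+\sigma)$, and by differentiation in $s$.

Compare the sum over $\sigma=j/n_a$, $0<j<n_a$, with weights $1/n_a$, to the principal value integral. The cotangent term contributes zero to both, since it is odd. The error is $O(\eta)$ for the logarithmic term and $O(1/n)$ for the smooth one. The other circles contribute smooth kernels, with error $O(1/n)$. So the discrete sums equal $P^0f+O(\eta)$ and $P^1f+O(\eta)$ in $C^\infty$, uniformly for $f$ in bounded sets. The self-interaction terms in $T_n$ equal $(\ell q/\vartheta,0)+O(\eta)$. By \eqref{eq:limit}, $T_n(x^0)=O(\eta)$.

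For the dependence on $W$, we use
$$G_W(x,\cdot)-G(x,\cdot)=(J-W)^{-1}\big(W\,G(x,\cdot)\big).$$
If $W\in\mathcal I$, then $W(y)G(\gamma(s),y)$ and $W(y)\nabla^xG(\gamma(s),y)$ are smooth in $(s,y)$, and they depend linearly and continuously on $W$. So $G_W-G=R_W-R$ and its $x$-gradient restrict to smooth kernels on $\Lambda\times\Lambda$, which depend smoothly on small $W$. Their derivatives at $W=0$, integrated against $q^0$, are $\psi\circ\gamma$ and $\nabla\psi\circ\gamma$ with $\psi=-J^{-1}(Ww)$. The corresponding discrete sums differ from these integrals by $O(1/n)$.

Finally, $T_n$ is linear in $q$ apart from the term $-q\log q/(2\pi n_a)$. It follows that, at points $x^0+O(\eta)$, the derivative of $T_n$ equals $\mathcal L+O(\eta)$ on bounded sets of directions. Integrating along the segment from $x_n$ to $x_n+y_n$ proves the lemma.
\end{proof}

\end{document}
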